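\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage[letterpaper,margin=1.35in]{geometry}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rec}{rec}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
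\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}
\title[Lifting semisimple Galois representations]{Lifting semisimple Galois representations of global fields modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every semisimple mod $p$ Galois representation of a global field lifts modulo $p^2$, with no restriction on the prime, the dimension, or the image. For odd $p$ and representations that stay absolutely irreducible in the cyclotomic tower, we also prove a Grunwald--Wang theorem for lifts to finite local rings. We use it to lift semisimple representations modulo every power of $p$, subject only to a local condition at the places above $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper addresses two questions about a continuous representation
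\[\rb\colon G_F \to \GL_n(k)\]
of the absolute Galois group of a global field $F$ over a finite field $k$ of characteristic $p$. The first is whether $\rb$ lifts to the ring $W_2(k)$ of Witt vectors of length two. The second is whether it lifts to more general finite rings, and with what local behavior. We assume throughout that $p$ is not the characteristic of $F$. In the excluded case, $G_F$ has $p$-cohomological dimension one and lifts always exist.

By Poitou--Tate duality, the global obstructions to both problems come from the first cohomology of the twisted adjoint module. The troublesome classes are those inflated from the image of $\rb$, and lifting theorems usually assume that there are none. We show that no such assumption is needed when $\rb$ is irreducible. The two questions are discussed in turn below.

\subsection{Lifting modulo $p^2$}
Our first result is the following.

\begin{thm}\label{thm:p2}
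Take $F$ to be a global field and $k$ to be a finite field. Then every continuous semisimple representation $\rb\colon G_F\to \GL_n(k)$ lifts to a continuous representation $G_F \to \GL_n(W_2(k))$.
\end{thm}

In particular, every irreducible representation $G_{\QQ}\to\GL_n(\Z/p\Z)$ is the reduction of a representation $G_{\QQ} \to \GL_n(\Z/p^2\Z)$.

The question of lifting modulo $p^2$ goes back to Khare \cite{Kha97}, who gave a positive answer for $n=2$ by an argument that Serre observed to work over any field. B\"ockle \cite{Boc03} gave a positive answer in every dimension for local fields, and for global fields when the image of $\rb$ is suitably large. Other cases of small dimension are due to De Clercq and Florence \cite{DCF22} and to Khare and Larsen \cite{KL20}. The method of Ramakrishna \cite{Ram99}, as extended by Fakhruddin, Khare, and Patrikis \cite{FKP21, FKP22}, gives lifts to characteristic zero when $p$ is large and further hypotheses hold. Recently, Scavia \cite{Sca26} has applied Poitou--Tate duality to the lifting problem for global fields.

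Theorem \ref{thm:p2} does not extend to arbitrary fields. For odd $p$ and $n\ge 3$, Merkurjev and Scavia \cite{MeSc24} show that the representation attached to a generic $\GL_n(\FF_p)$-extension does not lift modulo $p^2$. This representation is surjective, and hence absolutely irreducible.

The proof of Theorem \ref{thm:p2} is short. After a change of field, a class that could obstruct the lift becomes a first order deformation of $\rb$ that is trivial at every place. Such a deformation has constant character by the Chebotarev density theorem, and a lemma of Carayol \cite{Car94} then shows that it is trivial.

\subsection{Lifting to finite local rings}
The same idea gives a supply of auxiliary primes, and these allow us to go beyond $p^2$.

\subsubsection{Prescribing the local behavior}
We call $k$ \emph{large} for $\rb$ if it contains the eigenvalues of every element of $\rb(G_F)$.

\begin{thm}\label{thm:GW}
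Suppose that $p$ is odd or that $F$ contains $\sqrt{-1}$. Take $\rb\colon G_F\to\GL_n(k)$ to be a representation whose restriction to $G_{F(\mu_{p^\infty})}$ is absolutely irreducible. If $F$ contains $\mu_p$, assume that $k$ is large for $\rb$.

Choose a finite commutative local ring $A$ with residue field $k$, a finite set $S$ of places of $F$ containing those where $\rb$ ramifies, and a lift
\[\rho_v\colon G_v \to \GL_n(A)\]
of $\rb|_{G_v}$ for each $v$ in $S$. Then there is a lift $\rho\colon G_F\to\GL_n(A)$ of $\rb$ whose restriction to $G_v$ is equivalent to $\rho_v$ for every $v$ in $S$. Moreover, $\rho$ may be chosen so that the number of places where it ramifies is bounded in terms of $\rb$ and $S$ alone.
\end{thm}

For $n=1$, the existence of $\rho$ is the Grunwald--Wang theorem. If the field cut out by $\rb$ does not contain $\mu_p$, it follows from Neukirch's theorem on embedding problems with solvable kernel \cite{Neu79}. That condition fails, for instance, whenever $\det\rb$ is the cyclotomic character.

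\subsubsection{Lifting modulo $p^N$}
If we ask only for existence, the condition on the cyclotomic tower can be dropped.

\begin{thm}\label{thm:pN}
Suppose that $p$ is odd or that $F$ contains $\sqrt{-1}$, and take $\rb\colon G_F\to\GL_n(k)$ to be semisimple. At each place $v$ above $p$, assume either that $\rb$ is at most tamely ramified or that $H^2(G_v,\End\rb)=0$. Then there is a finite extension $k'/k$ such that $\rb$ lifts to $W_N(k')$ for every $N\ge 1$.
\end{thm}

The local assumption is empty when $F$ is a function field. For number fields, it is used only to produce local lifts above $p$. We do not obtain a lift to $W(k')$, because our auxiliary primes change with $N$.

\subsection{Layout of the paper}
Section \ref{sec:notation} fixes notation and recalls the duality theorems that we use. In Section \ref{sec:traces}, we prove a Hasse principle for the adjoint module and deduce Theorem \ref{thm:p2}. Section \ref{sec:GW} constructs the auxiliary primes and proves Theorem \ref{thm:GW}. In Section \ref{sec:two}, we prove Theorem \ref{thm:pN} and treat symplectic and orthogonal representations. Appendix \ref{app:local} contains a proof of B\"ockle's local theorem.

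\section{Notation and review of duality}\label{sec:notation}

\subsection{Conventions}
All representations and cochains are continuous. For each place $v$ of $F$, we choose a decomposition group $G_v\subseteq G_F$ and write $\rec_v\colon F_v^\times\to G_v^{\mathrm{ab}}$ for the local Artin map. Given a set $T$ of places, $G_{F,T}$ denotes the Galois group of the maximal extension of $F$ unramified outside $T$. We call $T$ \emph{suitable} if it is finite and nonempty and contains the archimedean places, the places above $p$, and the places where $\rb$ ramifies.

We write $V=k^n$ for the space of $\rb$, and we take
\[E=\End_k(V)\quad\text{and}\quad E(1)=E\otimes_{\FF_p}\mu_p,\]
with $G_F$ acting on $E$ by conjugation. If $k$ is large for $\rb$, then the simple constituents of the restriction of $V$ to any subgroup are absolutely simple. This is because an irreducible representation over $\overline{k}$ whose traces lie in the finite field $k$ is defined over $k$.

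A \emph{coefficient ring} is a finite commutative local ring $A$ with residue field $k$. We denote its maximal ideal by $\mm_A$. Two lifts to $A$ are \emph{equivalent} if they are conjugate by an element of the $p$-group $1+M_n(\mm_A)$.

\subsection{Obstruction classes}\label{ssec:obs}
A surjection $B'\to B$ of coefficient rings is \emph{small} if its kernel is generated by a nonzero element $\eta$ with $\eta\,\mm_{B'}=0$. For any coefficient ring $A$, the map $A\to k$ is a composition of small surjections.

Take $\Gamma$ to be one of the groups $G_F$, $G_{F,T}$, or $G_v$, and take $\rho\colon\Gamma\to\GL_n(B)$ to be a lift of $\rb$. Choosing a continuous map $\tilde\rho\colon\Gamma\to\GL_n(B')$ over $\rho$, we define a $2$-cocycle $o$ with values in $E$ by
\[\tilde\rho(g)\,\tilde\rho(h)=\big(1+\eta\, o(g,h)\big)\,\tilde\rho(gh).\]
Its class $o(\rho)\in H^2(\Gamma,E)$ vanishes exactly when $\rho$ lifts to a representation $\rho'$ over $B'$. In that case, the lifts of $\rho$ are the maps $(1+\eta z)\rho'$ with $z$ in $Z^1(\Gamma,E)$, and cohomologous cocycles give equivalent lifts.

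The notation $o(\rb)$ refers to the surjection $W_2(k)\to k$ with $\eta=p$. For a finite extension $k'/k$, the class $o(\rb\otimes k')$ is the image of $o(\rb)$ under the injection
\[H^2(\Gamma,E)\hookrightarrow H^2(\Gamma,E)\otimes_k k' = H^2(\Gamma,E\otimes_k k').\]

\subsection{A review of Poitou--Tate duality}
The trace form identifies $E(1)$ with the Cartier dual of $E$. For $0\le i\le 2$, local duality \cite[I.2]{Mil06} gives perfect $k$-bilinear pairings
\[\langle\,\,,\,\rangle_v\colon H^i(G_v,E)\times H^{2-i}(G_v,E(1))\to H^2(G_v,k\otimes\mu_p)\xrightarrow{\,\inv_v\,}k,\]
with Tate cohomology understood at archimedean places. At a finite place not above $p$ where $\rb$ is unramified, the two groups $H^1_{\mathrm{ur}}$ are orthogonal complements.

Write $\Sha^i(M)$ for the group of classes in $H^i(G_F,M)$ that vanish at every place. For suitable $T$, write $\Sha^i_T(M)$ for the group of classes in $H^i(G_{F,T},M)$ that vanish at every place of $T$.

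\begin{thm}[\cite{Mil06}, Theorem I.4.10]\label{thm:PT}
Take $T$ to be a suitable set of places.
\begin{enumerate}
\item The group $\Sha^2(E)$ is dual to $\Sha^1(E(1))$, and $\Sha^2_T(E)$ is dual to $\Sha^1_T(E(1))$.
\item Choose a $k$-subspace $L_v$ of $H^1(G_v,E)$ for each $v$ in $T$, and take
\[\Sel^{\perp}=\big\{c\in H^1(G_{F,T},E(1))\,:\, c|_{G_v}\in L_v^{\perp}\text{ for all }v\in T\big\}.\]
Suppose that classes $z_v\in H^1(G_v,E)$ satisfy
\[\sum_{v\in T}\langle z_v,\,c\rangle_v=0\quad\text{for all }c\in\Sel^{\perp}.\]
Then there is $z$ in $H^1(G_{F,T},E)$ with $z|_{G_v}-z_v\in L_v$ for all $v$ in $T$.
\end{enumerate}
\end{thm}
The second part is a restatement of the fact that the images of $H^1(G_{F,T},E)$ and $H^1(G_{F,T},E(1))$ in the sums of the local groups are orthogonal complements.

\section{Traces and the Hasse principle}\label{sec:traces}
In this section we prove Theorem \ref{thm:p2}. We first handle representations that remain absolutely irreducible over $F(\mu_p)$, and we then reduce to this case by changing the field.

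\subsection{The trace of a cohomology class}
\begin{defn}
Take $H$ to be a closed subgroup of $G_{F(\mu_p)}$. Given $c$ in $Z^1(H,E(1))$, we define a function $t_c\colon H\to k\otimes\mu_p$ by
\[t_c(h)=\tr\big(c(h)\,\rb(h)\big).\]
\end{defn}
A choice of generator of $\mu_p$ identifies $E(1)$ with $E$ as an $H$-module. The map $h\mapsto(1+\epsilon c(h))\rb(h)$ is then a representation over $k[\epsilon]/(\epsilon^2)$ with character $\tr\rb+\epsilon t_c$. So $t_c$ is a locally constant class function on $H$, and it depends only on the cohomology class of $c$.

The next lemma is the first order case of Carayol's theorem that a deformation of an absolutely irreducible representation is determined by its character. We recall the argument.

\begin{lem}[\cite{Car94}, Th\'eor\`eme 1]\label{lem:carayol}
If $\rb|_H$ is absolutely irreducible and $t_c=0$, then $c$ is a coboundary.
\end{lem}
\begin{proof}
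Identify $E(1)$ with $E$. Extend $\rb$ and $h\mapsto c(h)\rb(h)$ to $k$-linear maps $\rb$ and $D$ from the abstract group algebra $k[H]$ to $E$. Then $\tr\circ D=0$, and the cocycle relation reads
\[D(xy)=D(x)\,\rb(y)+\rb(x)\,D(y).\]
If $\rb(x)=0$, we find that $\tr(D(x)\rb(y))=0$ for every $y$. By Burnside's theorem, $\rb$ maps $k[H]$ onto $E$, so $D(x)=0$. Thus $D$ descends to a derivation of the matrix algebra $E$. Every such derivation is inner, so there is $X$ in $E$ with $D(x)=\rb(x)X-X\rb(x)$ for all $x$. This gives $c(h)=\rb(h)X\rb(h)^{-1}-X$.
\end{proof}

\begin{prop}\label{prop:hasse}
Suppose that the restriction of $\rb$ to $G_{F(\mu_p)}$ is absolutely irreducible. Then
\[\Sha^1(E(1))=0\quad\text{and}\quad\Sha^2(E)=0.\]
Consequently, given a small surjection $B'\to B$ and a lift $\rho\colon G_F\to\GL_n(B)$ of $\rb$, the representation $\rho$ lifts to $B'$ if and only if $\rho|_{G_v}$ lifts to $B'$ for every place $v$.
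\end{prop}
\begin{proof}
Take $H=G_{F(\mu_p)}$, and choose $c$ in $\Sha^1(E(1))$. The restriction of $c$ to $H$ is trivial on every decomposition group in $H$, so its trace vanishes on all of these groups. By the Chebotarev density theorem, this locally constant function vanishes on $H$. Lemma \ref{lem:carayol} gives $c|_H=0$. Since $[G_F:H]$ is prime to $p$, applying corestriction shows that $c=0$.

The vanishing of $\Sha^2(E)$ now follows from Theorem \ref{thm:PT} (1), and the last claim follows by applying this to $o(\rho)$.
\end{proof}

\begin{rmk}
The usual way to prove that $\Sha^1(E(1))$ vanishes is to embed it in the first cohomology of the finite group through which $G_F$ acts on $V$ and $\mu_p$. That cohomology group need not vanish. For example, the simple module of dimension $(p-1)/2$ for $\mathrm{SL}_2(\FF_p)$ has a nonsplit self-extension when $p\ge5$; see \cite{GHT17}.
\end{rmk}

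\subsection{Passing to a cyclotomic extension}
We will need the following standard consequence of Clifford theory.

\begin{lem}\label{lem:clifford}
Suppose that $\rb$ is irreducible and that $k$ is large for $\rb$. Take $K/F$ to be a Galois extension with procyclic Galois group. Then there is a finite subextension $L/F$ of $K/F$ and a $G_L$-stable subspace $U$ of $V$ such that $U$ is absolutely irreducible under $G_K$ and
\[V\cong\Ind_{G_L}^{G_F}U.\]
\end{lem}
\begin{proof}
By Clifford's theorem, $V$ is semisimple under $G_K$. Take $U$ to be an isotypic component and $G_L$ to be its stabilizer. Then $U$ is irreducible under $G_L$, and $V$ is induced from $U$. As $k$ is large, we have $\End_{G_L}(U)=k$ and $\End_{G_K}(U)\cong M_m(k)$ for some $m\ge1$.

By the Skolem--Noether theorem, a topological generator of $\Gal(K/L)$ acts on $M_m(k)$ as conjugation by some matrix. The centralizer of this matrix is $\End_{G_L}(U)=k$, which forces $m=1$.
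\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p2}]
Semisimplicity is preserved by finite extensions of $k$, and we saw in Section \ref{ssec:obs} that the vanishing of $o(\rb)$ may be checked after such an extension. So we may assume that $k$ is large. Lifting each summand separately, we may also assume that $\rb$ is irreducible.

Apply Lemma \ref{lem:clifford} with $K=F(\mu_p)$. Since $L(\mu_p)=K$, Proposition \ref{prop:hasse} applies to the representation $U$ of $G_L$. By B\"ockle's theorem, stated below as Theorem \ref{thm:local}, $U$ lifts to $W_2(k)$ at every place of $L$. It therefore lifts to a representation $\tilde U$ of $G_L$ on a free $W_2(k)$-module. Then $\Ind_{G_L}^{G_F}\tilde U$ is free over $W_2(k)$, and its reduction is $V$.
\end{proof}

\section{Lifts with prescribed local behavior}\label{sec:GW}
We now turn to Theorem \ref{thm:GW}. Proposition \ref{prop:hasse} cannot simply be iterated, as a lift may ramify at new places where the next lifting problem has no local solution. We will instead confine the new ramification to places where it is harmless.

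\begin{notat}\label{notat:GW}
Fix $\rb$, $A$, $S$, and the $\rho_v$ as in Theorem \ref{thm:GW}. An unramified local representation has an unramified lift to $A$. At an archimedean place, $G_v$ has order prime to $p$, so a lift exists there too. We may therefore enlarge $S$ and assume that it is suitable.

Take $p^e$ to be the exponent of the group $1+M_n(\mm_A)$. Take $p^s$ to be the number of $p$-power roots of unity in $F$, and take $\zeta\in F$ to be a root of unity of order $p^s$. We set
\[K=F(\mu_{p^{e+s+1}})\quad\text{and}\quad H=G_K.\]
By assumption, $\rb|_H$ is absolutely irreducible. Finally, we write $\kappa\in H^1(G_F,\mu_p)$ for the Kummer class of $\zeta$, and we write $c_0\in H^1(G_F,E(1))$ for its image under the inclusion of the scalar matrices. Note that $c_0=0$ if $s=0$.
\end{notat}

\begin{lem}\label{lem:kernel}
The kernel of the restriction map $H^1(G_F,E(1))\to H^1(H,E(1))$ is $k\cdot c_0$.
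\end{lem}
\begin{proof}
By Schur's lemma and the inflation-restriction sequence, the kernel is $H^1(\Gal(K/F),k\otimes\mu_p)$. If $s=0$, some element of the abelian group $\Gal(K/F)$ acts on $\mu_p$ by a scalar other than $1$, so this cohomology group vanishes. If $s>0$, our assumptions give $p^s>2$, so $\Gal(K/F)$ is a nontrivial cyclic $p$-group. It acts trivially on $\mu_p$, and its homomorphisms to $k\otimes\mu_p$ are the multiples of $\kappa$.
\end{proof}

\subsection{Auxiliary places}
\begin{defn}\label{defn:aux}
An \emph{auxiliary place} is a place $w$ outside $S$ that splits completely in $K$. For such a place, we choose a Frobenius element $\sigma_w\in G_w$ and an element $\tau_w$ of the inertia group that generates its maximal pro-$p$ quotient.

Given a coefficient ring $B$ that is a quotient of $A$, we call a lift $\rho\colon G_w\to\GL_n(B)$ of $\rb|_{G_w}$ \emph{admissible} if
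\[\rho(\tau_w)=1+x\,\rho(\sigma_w)\quad\text{for some }x\in\mm_B.\]
We take $L_w\subseteq H^1(G_w,E)$ to be the space of classes of cocycles $z$ for which $z(\tau_w)$ lies in $k\cdot\rb(\sigma_w)$.
\end{defn}
Since $\rb$ is unramified at $w$, the value $z(\tau_w)$ depends only on the class of $z$.

\begin{lem}\label{lem:aux}
Take $w$ to be an auxiliary place, and take $B'\to B$ to be a small surjection between quotients of $A$, with kernel generated by $\eta$.
\begin{enumerate}
\item Every admissible lift to $B$ is the reduction of an admissible lift to $B'$.
\item If $\rho'$ is an admissible lift to $B'$ and $z$ is a cocycle with class in $L_w$, then $(1+\eta z)\rho'$ is admissible.
\item We have $L_w^{\perp}=\big\{c\in H^1_{\mathrm{ur}}(G_w,E(1))\,:\,t_c(\sigma_w)=0\big\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $q$ to be the order of the residue field at $w$, so that $q\equiv1\bmod p^{e+s+1}$. Any lift of $\rb|_{G_w}$ sends inertia into a $p$-group. It thus factors through the quotient $\Z_p\rtimes\widehat{\Z}$ of $G_w$, which is generated by $\tau_w$ and $\sigma_w$ subject to
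\begin{equation}\label{eq:tame}
\sigma_w\tau_w\sigma_w^{-1}=\tau_w^{\,q}.
\end{equation}
Take any $\varphi\in\GL_n(B')$ lifting $\rb(\sigma_w)$ and any $x\in\mm_{B'}$. The matrix $1+x\varphi$ commutes with $\varphi$, and its order divides $p^e$, and hence $q-1$. So the assignment $\sigma_w\mapsto\varphi$, $\tau_w\mapsto1+x\varphi$ respects \eqref{eq:tame} and defines an admissible lift. As $\varphi$ and $x$ are unconstrained, this gives the first part.

For the second part, suppose that $\rho'$ corresponds to $(\varphi,x)$ and that $z(\tau_w)=a\,\rb(\sigma_w)$. Then $(1+\eta z)\rho'$ sends $\sigma_w$ to $\varphi_1=(1+\eta z(\sigma_w))\varphi$. Since $\eta\,\mm_{B'}=0$, it sends $\tau_w$ to
\[(1+\eta a\varphi)(1+x\varphi)\,=\,1+(x+\eta a)\varphi\,=\,1+(x+\eta a)\varphi_1.\]

For the third part, choose a homomorphism $\chi\colon G_w\to\FF_p$ with $\chi(\tau_w)=1$. The element $\rb(\sigma_w)$ of $E$ is fixed by $G_w$, and
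\[L_w=H^1_{\mathrm{ur}}(G_w,E)+k\cdot\chi\,\rb(\sigma_w).\]
So $L_w^{\perp}$ consists of the unramified classes $c$ satisfying
\[\inv_w\big(\chi\cup\tr(\rb(\sigma_w)\,c)\big)=0.\]
Here $\tr(\rb(\sigma_w)c)$ is the unramified homomorphism $G_w\to k\otimes\mu_p$ taking $\sigma_w$ to $t_c(\sigma_w)$. Because $\chi$ is ramified, the invariant vanishes exactly when this homomorphism does.
\end{proof}

\begin{prop}\label{prop:kill}
There is a set $Q$ of at most $\dim_kH^1(G_{F,S},E(1))$ auxiliary places such that
\[\big\{c\in H^1(G_{F,S\cup Q},E(1))\,:\,c|_{G_w}\in L_w^{\perp}\text{ for all }w\in Q\big\}\,\subseteq\, k\cdot c_0.\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:aux} (3), the left hand side is the subspace of the finite group $H^1(G_{F,S},E(1))$ cut out by the linear conditions $t_c(\sigma_w)=0$ for $w$ in $Q$. Starting from the empty set, suppose that this subspace contains a class $c$ outside $k\cdot c_0$. By Lemma \ref{lem:kernel}, $c|_H$ is nonzero. By Lemma \ref{lem:carayol}, there is then some $h$ in $H$ with $t_c(h)\ne0$.

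Choose a finite Galois extension of $F$ that contains $K$ and through which $\rb$ and a cocycle representing $c$ factor. By the Chebotarev density theorem, there is a place $w$ outside $S\cup Q$ and a choice of $G_w$ such that $\sigma_w$ and $h$ agree on this extension. Then $w$ is auxiliary and $t_c(\sigma_w)\neq0$. Adding $w$ to $Q$ lowers the dimension of the subspace, and we repeat as necessary.
\end{proof}

\begin{rmk}
Places with $q\equiv1$ modulo a high power of $p$ are used to keep embedding problems locally solvable in the theorem of Scholz and Reichardt \cite[Chapter 2]{Ser92}. Lifting by annihilating a dual Selmer group is the method of Ramakrishna \cite{Ram99}, in the form given to it by Taylor \cite{Tay03}. The primes of the Taylor--Wiles method, as in \cite{CHT08, Tho12}, test $c(\sigma_w)$ against projections to generalized eigenspaces of $\rb(\sigma_w)$, and they are used under a bigness or adequacy hypothesis. Definition \ref{defn:aux} is designed to test $c(\sigma_w)$ against $\rb(\sigma_w)$ itself, which is what makes Lemma \ref{lem:carayol} applicable.
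\end{rmk}

\subsection{The effect of roots of unity}
When $s>0$, no auxiliary place detects the class $c_0$. This class accounts for a reciprocity law for the determinant, which we can satisfy by adding one place to $S$.

\begin{lem}\label{lem:u}
Suppose $s>0$. There is a place $u$ outside $S$, depending only on $\rb$ and $S$, and a lift $\rho_u$ of $\rb|_{G_u}$ to $A$, such that $c_0|_{G_u}\neq0$ and
\begin{equation}\label{eq:recip}
\prod_{v\in S\cup\{u\}}\det\rho_v(\rec_v\zeta)=1.
\end{equation}
\end{lem}
\begin{proof}
Choose $g_0$ in $G_F$ acting nontrivially on $\zeta^{1/p}$. By Burnside's theorem, the image of the coset $g_0G_{F(\mu_{p^\infty})}$ under $\rb$ spans $E$, so this coset contains an element $g$ with $\tr\rb(g)\neq0$. Choose $u$ outside $S$ with a Frobenius element $\sigma_u$ that agrees with $g$ on $V$ and on $\zeta^{1/p}$. Then
\[t_{c_0}(\sigma_u)=\tr\rb(g)\otimes\kappa(g)\ne0,\]
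so $c_0|_{G_u}\ne0$.

The eigenvalues of $\rb(\sigma_u)$ lie in $k$, and their sum is nonzero. One of them therefore has multiplicity $m$ prime to $p$. This gives a decomposition $V=V_1\oplus V_2$ of unramified representations of $G_u$ with $\dim V_1=m$.

Take $a=\prod_{v\in S}\det\rho_v(\rec_v\zeta)$. Then $a^{p^s}=1$, so $a$ lies in $1+\mm_A$ and some power $b$ of $a$ satisfies $b^m=a^{-1}$. Since $\zeta^{1/p}$ is not in $F_u$, the group $\langle\zeta\rangle$ is a direct factor of $F_u^\times$. By local class field theory, there is a character $\psi\colon G_u\to\langle b\rangle$ with $\psi(\rec_u\zeta)=b$. Choose unramified lifts $\tilde V_1$ and $\tilde V_2$ of $V_1$ and $V_2$ to $A$, and take $\rho_u$ to be $(\tilde V_1\otimes\psi)\oplus\tilde V_2$. Then $\det\rho_u(\rec_u\zeta)=b^m$, which gives \eqref{eq:recip}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:GW}}
If $s>0$, we add the place $u$ of Lemma \ref{lem:u} to $S$, together with its lift $\rho_u$. We then choose $Q$ as in Proposition \ref{prop:kill} and take $T=S\cup Q$. The size of $T$ is bounded independently of $A$ and of the $\rho_v$.

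Take $L_v=0$ for $v$ in $S$, and take $L_w$ as in Definition \ref{defn:aux} for $w$ in $Q$. In the notation of Theorem \ref{thm:PT}, we have
\begin{equation}\label{eq:dual}
\Sha^1_T(E(1))\,\subseteq\,\Sel^{\perp}\,\subseteq\, k\cdot c_0.
\end{equation}
The class $c_0$ is zero if $s=0$, and it is nontrivial at $u$ if $s>0$. In both cases $\Sha^1_T(E(1))=0$, so
\begin{equation}\label{eq:sha2}
\Sha^2_T(E)=0.
\end{equation}

Given a coefficient ring $B$ that is a quotient of $A$, call a lift $\rho\colon G_{F,T}\to\GL_n(B)$ \emph{good} if it is equivalent to the reduction of $\rho_v$ at each $v$ in $S$ and admissible at each $w$ in $Q$. The representation $\rb$ is good. So it suffices to show that a good lift $\rho$ over $B$ lifts to a good lift over $B'$ whenever $B'\to B$ is a small surjection between quotients of $A$. Take $\eta$ to be a generator of its kernel.

We first choose a lift $\rho'_v$ of $\rho|_{G_v}$ to $B'$ for each $v$ in $T$. For $v$ in $S$, we take it to be equivalent to the reduction of $\rho_v$, as we may by lifting the conjugating matrix. For $v$ in $Q$, we take it to be admissible, using Lemma \ref{lem:aux} (1). The existence of these lifts shows that $o(\rho)$ lies in $\Sha^2_T(E)$. By \eqref{eq:sha2}, $\rho$ has a lift $\rho'\colon G_{F,T}\to\GL_n(B')$. Define cocycles $z_v\in Z^1(G_v,E)$ by
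\begin{equation}\label{eq:zv}
\rho'_v=(1+\eta z_v)\,\rho'|_{G_v}\quad\text{for }v\in T.
\end{equation}

\begin{lem}\label{lem:orth}
We have $\sum_{v\in T}\langle z_v,\,c_0\rangle_v=0$.
\end{lem}
\begin{proof}
We may assume $s>0$. By \cite[(7.2.13)]{NSW08}, we have
\[\langle z_v,\,c_0\rangle_v=\inv_v(\tr z_v\cup\kappa)=\pm(\tr z_v)(\rec_v\zeta),\]
with a sign that does not depend on $v$. Taking determinants in \eqref{eq:zv} gives
\[\prod_{v\in T}\det\rho'_v(\rec_v\zeta)\,=\,\Big(1+\eta\sum_{v\in T}(\tr z_v)(\rec_v\zeta)\Big)\prod_{v\in T}\det\rho'(\rec_v\zeta).\]
It thus suffices to show that both products equal $1$.

The product on the right is $1$ by Artin reciprocity, since $\det\rho'$ is unramified outside $T$ and $\zeta$ is a unit at every finite place. On the left, the factors from $S$ have product $1$ by \eqref{eq:recip}. For $w$ in $Q$, we can write $\zeta=\xi^{p^e}$ for a root of unity $\xi$ in $F_w$. The element $\rec_w\xi$ lies in the image of inertia, and $\rho'_w$ maps inertia into $1+M_n(\mm_{B'})$, which has exponent dividing $p^e$. So the factor at $w$ is $1$ as well.
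\end{proof}

By \eqref{eq:dual}, Lemma \ref{lem:orth}, and Theorem \ref{thm:PT} (2), there is a cocycle $z\in Z^1(G_{F,T},E)$ such that the class of $z|_{G_v}-z_v$ lies in $L_v$ for every $v$ in $T$. Take $\rho''=(1+\eta z)\rho'$. Then
\[\rho''|_{G_v}=\big(1+\eta(z|_{G_v}-z_v)\big)\,\rho'_v.\]
This is equivalent to $\rho'_v$ for $v$ in $S$, and it is admissible for $v$ in $Q$ by Lemma \ref{lem:aux} (2). So $\rho''$ is a good lift of $\rho$, and the theorem follows.\qed

\begin{rmk}
The ring $A$ cannot be replaced by $W(k)$ in Theorem \ref{thm:GW}, even for $n=1$. For odd $p$, a character $G_{\QQ}\to1+p\Z_p$ factors through the cyclotomic $\Z_p$-extension, so it cannot be trivial at one prime and nontrivial at another.
\end{rmk}

\section{Two applications}\label{sec:two}

\subsection{Lifting modulo every power of $p$}
We will use the following result of Clozel, Harris, and Taylor \cite[Section 2.4.4]{CHT08}, which comes from their construction of minimally ramified lifts. If $v$ is a finite place not above $p$, then any representation $G_v\to\GL_n(k)$ lifts to $W(k')$ for some finite extension $k'/k$.

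\begin{proof}[Proof of Theorem \ref{thm:pN}]
We may assume that $k$ is large and that $\rb$ is irreducible. Our assumption on $p$ and $F$ ensures that $\Gal(F(\mu_{p^\infty})/F)$ is procyclic. By Lemma \ref{lem:clifford}, we can write $V=\Ind_{G_L}^{G_F}U$, where $U$ is absolutely irreducible under $G_{L(\mu_{p^\infty})}$.

We claim that, after one further finite extension of $k$, the representation $U|_{G_w}$ lifts to every $W_N(k)$ at each of the finitely many places $w$ of $L$ where $U$ ramifies. If $w$ is archimedean, then $G_w$ has order prime to $p$ and there is no obstruction. If $w$ is finite and not above $p$, this is the result quoted above. This leaves the case where $w$ lies over a place $v$ of $F$ above $p$.

If $\rb$ is at most tamely ramified at $v$, then $G_w$ acts on $U$ through an extension of $\widehat{\Z}$ by a finite group of order prime to $p$. Such an extension has $p$-cohomological dimension one, so all obstructions vanish. Otherwise we have $H^2(G_v,E)=0$. The block diagonal endomorphisms of $V$ form a direct summand of $E$ isomorphic to $\Ind_{G_L}^{G_F}\End U$. By the double coset formula and Shapiro's lemma, $H^2(G_w,\End U)$ is a direct summand of $H^2(G_v,E)$, so the obstructions again vanish. This proves the claim.

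Theorem \ref{thm:GW}, applied over $L$ with $A=W_N(k)$, now gives a lift of $U$ for every $N$. Inducing these lifts to $G_F$ gives the theorem.
\end{proof}

\subsection{Symplectic and orthogonal representations}
For odd $p$, the lift in Theorem \ref{thm:p2} can be made to respect a pairing.

\begin{cor}
Suppose $p$ is odd. Take $\mathcal{G}$ to be the similitude group of a perfect symmetric or alternating form on $W(k)^n$, and take $\rb\colon G_F\to\mathcal{G}(k)$ to be a homomorphism that is semisimple on $k^n$. Choose a character $\nu\colon G_F\to W_2(k)^\times$ lifting the multiplier of $\rb$. Then $\rb$ has a lift $G_F\to\mathcal{G}(W_2(k))$ with multiplier $\nu$.
\end{cor}
\begin{proof}
The group $\mathcal{G}$ is smooth, and every element of $1+pW_2(k)$ is a square in $1+pW_2(k)$. So we may choose the map $\tilde\rho$ of Section \ref{ssec:obs} to take each $g$ to an element of $\mathcal{G}(W_2(k))$ with multiplier $\nu(g)$. The resulting cocycle takes values in the module $E^-$ of skew-adjoint endomorphisms, and its class in $H^2(G_F,E^-)$ is the obstruction to the desired lift. This class maps to $o(\rb)$, which is zero by Theorem \ref{thm:p2}. Since $p$ is odd, $E^-$ is a direct summand of $E$, so the class is itself zero.
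\end{proof}

\appendix
\section{Local lifts modulo $p^2$}\label{app:local}

The following theorem is due to B\"ockle \cite{Boc03}. We need it at every place, including the real places when $p=2$, so we give a proof that covers all cases at once.

\begin{thm}\label{thm:local}
For any place $v$ of $F$, every representation $\rb\colon G_v\to\GL_n(k)$ lifts to $W_2(k)$.
\end{thm}

\begin{lem}\label{lem:commute}
Take $\rb\colon\Gamma\to\GL_n(k)$ to be a representation of a profinite group, and take $f\in E$ to be an endomorphism commuting with $\rb(\Gamma)$. Then $\tr(o(\rb)f)$ is zero in $H^2(\Gamma,k)$.
\end{lem}
\begin{proof}
We may extend $k$ and treat each generalized eigenspace of $f$ separately. So we may assume that $f=\lambda+J$, where $\lambda$ is a scalar and $J$ is a nilpotent matrix in Jordan form. The class $\tr o(\rb)$ equals $o(\det\rb)$, which vanishes because $\det\rb$ has a Teichm\"uller lift. It remains to consider $J$.

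View $J$ as a matrix of zeros and ones over $W_2(k)$, and take $\tilde\rho(g)$ to be the entrywise Teichm\"uller lift of $\rb(g)$. For any matrix $X$, each entry of $XJ$ and of $JX$ is either zero or a single entry of $X$. The equation $XJ=JX$ therefore says that certain entries of $X$ are equal and that certain others vanish. Since $\rb(g)$ commutes with $J$, so does $\tilde\rho(g)$.

It follows that the cocycle $o$ defined from $\tilde\rho$ takes values in the centralizer of $J$. Then $o(g,h)J$ is nilpotent for all $g$ and $h$, and its trace is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By local duality, it suffices to show that $\tr(o(\rb)\cup f)$ vanishes in $H^2(G_v,k\otimes\mu_p)$ for every $f$ in $H^0(G_v,E(1))$. The extension $F_v(\mu_p)/F_v$ has degree prime to $p$, so we may check this after restricting to the absolute Galois group of $F_v(\mu_p)$. There $E(1)$ is isomorphic to $E$, and Lemma \ref{lem:commute} applies.
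\end{proof}

\end{document}
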